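# Black noise in every dimension: commutative, quantum and free

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $d\ge1$ we construct a continuum of black noises over $\mathbb R^d$, each covariant under all diffeomorphisms. They can be commutative, tensor-factorize into injective factors of type $\mathrm{II}_1$ or $\mathrm{III}_\lambda$ ($0<\lambda\le 1$), or factorize as free products. This settles the existence of black noise in dimensions $d\ge3$, and the conjecture of Hellmich, Köstler and Kümmerer that quantum black noises exist. We also determine all types of scalar-expected continuous Bernoulli shifts, and obtain a continuum of extendable $E_0$-semigroups on the hyperfinite $\mathrm{II}_1$ factor.

## 1. Introduction

A noise assigns independent algebras of observables to disjoint regions, so that the pieces of a region generate its algebra. It is *black* if it has no nonzero additive observable. Tsirelson and Vershik [TV] proved that black noises over $\mathbb R$ exist; see [Ts] for a survey. We address three problems.

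**Higher dimensions.** The known black noises over $\mathbb R^2$ include critical percolation [SS], the Brownian web [EF] and the directed landscape ([GGH, §7], following [HP]). Ellis and Feldheim ask for "an example of a black noise in three dimensions or higher" [EF, Open Problem 3]; see also [Vi].

**Quantum black noise.** Hellmich, Köstler and Kümmerer [HKK] introduced noncommutative noises under the name *continuous Bernoulli shifts*. They had no locally minimal nonclassical quantum example, and conjectured that quantum black noises exist (Remark 4.7.7). They proved that the algebra of a scalar-expected shift is finite or of type III. They expected that types $\mathrm I_n$ ($n\geq2$) and $\mathrm{III}_0$ cannot occur (Remarks 3.2.3 and 4.7.4).

**$E_0$-semigroups.** Margetts and Srinivasan found countably many non-cocycle-conjugate $E_0$-semigroups on the hyperfinite $\mathrm{II}_1$ factor [MS1], and uncountably many on infinite factors [MS2]. The Clifford and free flows are not extendable [BISS], and [MS1, §3] asks for an extendable example on a $\mathrm{II}_1$ factor.

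To my knowledge, no black noise in dimension $d\ge3$, and no black noise of factors in any dimension, was previously known.

### Definitions

A *probability space* $(A,\psi)$ is a von Neumann algebra with separable predual and a faithful normal state. We write $\psi$ for all our states and view $A$ inside $L^2(A)$, with $\|a\|_2=\psi(a^*a)^{1/2}$. Convergence of operators on $L^2$ means strong convergence.

A *subalgebra* is a unital von Neumann subalgebra invariant under the modular group. By Takesaki's theorem it has a $\psi$-preserving conditional expectation, which we identify with the projection onto its $L^2$-space. An *embedding* is a state-preserving isomorphism onto a subalgebra.

*Independent* has one of two meanings, fixed in each construction: tensor independent (the algebras commute and $\psi(ab)=\psi(a)\psi(b)$), or free. Both notions pass to closures of increasing unions. Both satisfy:

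**(I)** If $B_1,B_2$ are independent and $C_i\subset B_i$ are subalgebras, then $E_{B_1}=E_{C_1}$ on $C_1\vee C_2$.

A closed subset of $\mathbb R^d$ is *thin* if each of its compact subsets has upper box dimension less than $d$.

**Definition.** A *covariant noise* over $\mathbb R^d$ is a probability space $A$ with subalgebras $A(U)$, indexed by open sets and with expectations $E_U$, such that:

- **(N1)** $A(\mathbb R^d)=A$; $A(U)=\mathbb C$ exactly when $U=\emptyset$; $A(\bigcup U_i)=\bigvee A(U_i)$; and $E_UE_V=E_{U\cap V}$.
- **(N2)** Disjoint open sets have independent algebras.
- **(N3)** $A(U\setminus\Sigma)=A(U)$ for every thin $\Sigma$.
- **(N4)** The group of all smooth diffeomorphisms of $\mathbb R^d$ acts by state-preserving automorphisms $\alpha_g$, continuously on $L^2(A)$ for the compact-open $C^\infty$ topology. Moreover $\alpha_gA(U)=A(gU)$, and $\alpha_g$ is the identity on $A(U)$ if $g$ is the identity on $U$.

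An interval $I$ will also stand for the slab $\operatorname{int}I\times\mathbb R^{d-1}$. A vector $f\in L^2(A)$ is *linear* if
$$E_{(r,t)}f=E_{(r,s)}f+E_{(s,t)}f\qquad(r<s<t).$$
The noise is *black* if $0$ is the only linear vector.

A vector that is additive over boxes is linear, by (N1). So a commutative covariant black noise, restricted to boxes and translations, is a $d$-dimensional black noise in the sense of [EF]. (Use [Ma] to realize the translations as point maps.)

### Results

**Theorem A.** *For every $d\ge1$ there is a continuum of covariant black noises over $\mathbb R^d$ of each of the following kinds.*

1. *$A$ is commutative.*
2. *Independence is tensor independence, and all $A(U)$, $U\ne\emptyset$, are injective factors of one prescribed type: $\mathrm{II}_1$, or $\mathrm{III}_\lambda$ with $0<\lambda\le1$.*
3. *Independence is freeness, and $A\cong L(\mathbb F_\infty)$.*

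*Distinct members $A,A'$ of a family are not even locally isomorphic. That is, for no nonempty open $O$ is there a $*$-isomorphism $A(O)\to A'(O)$ carrying $A(U)$ onto $A'(U)$ for all open $U\subset O$.*

A *scalar-expected continuous Bernoulli shift* [HKK] is a probability space with an ergodic state-preserving flow $S$ and a monotone family of subalgebras $A_I$ indexed by intervals. The bounded intervals generate $A$, one has $S_tA_I=A_{I+t}$, and $E_IE_{I'}=\psi(\cdot)1$ for disjoint $I,I'$. (Ergodicity follows from the other conditions.) The shift is *locally minimal* if $A_I\vee A_{I'}=A_{I\cup I'}$ whenever $I\cup I'$ is an interval.

The values of a centred additive cocycle are linear vectors. So a black shift has no nonzero such cocycle, and by [HKK, Theorem 6.4.1] it has only scalar unitary cocycles.

**Theorem B.** *Locally minimal black scalar-expected continuous Bernoulli shifts exist with algebra of each of the types $\mathrm I_n$ ($1\le n<\infty$), $\mathrm{II}_1$ and $\mathrm{III}_\lambda$ ($0\le\lambda\le1$). In types II and III the algebra can be taken to be a factor.*

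These are all the types not excluded by [HKK, Theorem 3.2.1]. In particular, both nonexistence conjectures in [HKK] are false.

An $E_0$-semigroup $\rho$ on $M$ is *pure* if $\bigcap_t\rho_t(M)=\mathbb C$. It is *extendable* if $\rho$ and its modular conjugate on $M'$ extend jointly to an $E_0$-semigroup on $B(L^2(M))$.

**Corollary C.** *The hyperfinite $\mathrm{II}_1$ factor, and each injective $\mathrm{III}_\lambda$ factor with $0<\lambda\le1$, carries a continuum of pairwise non-cocycle-conjugate, pure, extendable $E_0$-semigroups. Their extensions have Arveson type $\mathrm{II}_0$.*

An extendable $\mathrm{II}_1$ example of Arveson type I can also be extracted from the Poisson factors of [CJ]. The substance of the corollary is the continuum and the type.

### The idea

We realize a Poisson process as a thinning of a denser one. A particle survives when its colour, plus the number of auxiliary "witness" particles in a tiny region around it, is $0$ modulo $n$. This rule has arbitrarily short range, but losing a small fraction of the witnesses destroys almost all information about the survivors. Iterating the rule gives a black noise.

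Two additions give the rest. Letting particles carry frames makes the rule almost equivariant under diffeomorphisms. Replacing the colour algebra $\mathbb C^n$ by $M_n$ destroys the centre.

Limits of short-range factors go back to [TV]. Our passage from almost equivariance to equivariance follows the pattern of the Anosov–Katok method and of Elliott's approximate intertwining. The parameters are chosen recursively, and we do not claim that the examples are scaling limits of natural lattice models.

## 2. From twists to black noise

Write $|U|$ for Lebesgue measure and $U^{+r}$ for the open $r$-neighbourhood of $U$. Put
$$U^{-r}=\{x:\overline B(x,r)\subset U\}.$$
For integers $n\ge2$ and $p\ge1$, define two complementary *combs*
$$V_{n,p}=\{x:px_1\in(\tfrac1n,1)+\mathbb Z\},\qquad V'_{n,p}=\{x:px_1\in(0,\tfrac1n)+\mathbb Z\}.$$

Let $G_m$ be the set of $C^1$ diffeomorphisms $g$ of $\mathbb R^d$ for which $|g(0)|$, $\sup\|Dg\|$, $\sup\|(Dg)^{-1}\|$ and the Lipschitz constant of $Dg$ are all at most $m$. Give $G_m$ the topology of locally uniform $C^1$ convergence. The union $G=\bigcup_mG_m$ is a group.

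A *stage* is a probability space $N$ with subalgebras $N(U)$ satisfying (N1), (N2) and the following two conditions.

- **(S1)** $E_{U_i}\to1$ whenever $|B\setminus U_i|\to0$ for every ball $B$.
- **(S2)** $G$ acts by state-preserving automorphisms, with the covariance and locality properties in (N4). Each map $g\mapsto\alpha_gf$ is continuous on each $G_m$.

A class $\mathcal C$ of stages is *twistable* if the following holds. Given $N\in\mathcal C$, a finite subset $F$ of the unit ball of $L^2(N)$, an integer $n\ge2$ and $r>0$, there are $N'\in\mathcal C$ and an embedding $j:N\to N'$, called a *twist*, such that:

- **(T1)** $j(N(U))\subset N'(U^{+r})$ for all open $U$.
- **(T2)** $\|\alpha_gjf-j\alpha_gf\|_2\le2^{-n}$ for $f\in F$ and $g\in G_n$.
- **(T3)** For all sufficiently large $p$, all $f\in F$ and $V\in\{V_{n,p},V'_{n,p}\}$,
$$\|E_Vjf-\psi(f)1\|_2\le2n^{-1/2}.$$

**Proposition 1.** *Let $\mathcal C$ be twistable and $N_1\in\mathcal C$. There are integers $n_k>k$ and $p_k$ with the following property. Put $V_k=V_{n_k,p_k}$ and $V_k'=V'_{n_k,p_k}$. For each infinite $J\subset\mathbb N$ there is a covariant black noise $A^J$, the inductive limit of stages $N_1\subset N_2\subset\cdots$ in $\mathcal C$, such that*
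$$E_{V_k},\,E_{V'_k}\to E_\emptyset\ \text{ along }J,\qquad E_{V_k}\to1\ \text{ along }\mathbb N\setminus J.\tag{1}$$
*The $k$-th inclusion is a twist with parameter $n_k$ if $k\in J$, and the identity otherwise. If $J'\setminus J$ is infinite, then $A^J$ and $A^{J'}$ are not locally isomorphic.*

**Proof. Step 1: the recursion.** Suppose $N_k$ has been built for each of the finitely many possible sets $J\cap[1,k-1]$. Each numerical choice below is made for all these histories at once.

Fix a dense sequence in the unit ball of each $L^2(N_k)$. Let $F_k$ consist of the first $k$ terms of the sequences for $N_1,\dots,N_k$. The sets $F_k$ increase with $k$. Write $E^k_U$ for the projection onto $L^2(N_k(U))$, and put $\delta_0=1$.

(a) By (S1), choose $\delta_k\le\delta_{k-1}/2$ so small that
$$\|f-E^k_Uf\|_2\le1/k\qquad(f\in F_k)\tag{2}$$
whenever $|\mathbb R^d\setminus U|\le1/\log(1/\delta_k)$. If $k>1$, also require (2) for $U=(V_{k-1}\cup V'_{k-1})^{-\delta_k}$.

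(b) Choose $n_k>k$ so large that (2) holds for $U=V_{n_k,p}$ and every $p$. This is possible by (S1), since $|B\setminus V_{n,p}|\le C_B/n$ uniformly in $p$.

(c) If $k\in J$, obtain $N_{k+1}$ by a twist with data $(F_k,n_k,\delta_k/2)$. Otherwise put $N_{k+1}=N_k$. Choose $p_k$ so that (T3) holds for all the twists just made.

Fix $J$ and let $A$ be the inductive limit. The embeddings intertwine the modular groups, so $A$ is a probability space and the $N_k$ are subalgebras. We regard $E^k_U$ as a projection on $L^2(A)$. Define
$$A(U)=\bigvee_kN_k(U^{-\delta_k}).$$
By (T1) these algebras increase with $k$. Hence $E^k_{U^{-\delta_k}}\uparrow E_U$.

**Step 2: (N1)–(N3).** Since $(U\cap V)^{-\delta}=U^{-\delta}\cap V^{-\delta}$, we have $E_UE_V=E_{U\cap V}$. Independence and the first two assertions of (N1) also pass to the limit. If $U_i\uparrow U$, then $U_i^{-\delta}\uparrow U^{-\delta}$ by compactness of closed balls, so $A(U)=\bigvee A(U_i)$.

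Let $\Sigma$ be compact and thin. Its closed $\delta$-neighbourhood has measure $O(\delta^a)$ for some $a>0$, which is less than $1/\log(1/\delta)$ for small $\delta$. By (a),
$$E^k_{(\mathbb R^d\setminus\Sigma)^{-\delta_k}}\to1.\tag{3}$$
So $E_{\mathbb R^d\setminus\Sigma}=1$, and therefore $E_{U\setminus\Sigma}=E_U$. For noncompact $\Sigma$, exhaust $U$ by bounded open sets. This proves (N3).

Let $B_1,\dots,B_m$ be balls and $\Sigma$ the union of their boundaries. Then $(\bigcup B_i\setminus\Sigma)^{-\delta}\subset\bigcup B_i^{-\delta}$. By (N3) it follows that $A(\bigcup B_i)=\bigvee A(B_i)$. Any union $\bigcup U_i$ of open sets is a countable union of balls, each contained in some $U_i$. This completes (N1).

**Step 3: comparison of expectations.** Let $U,U'$ be disjoint open sets and $f\in L^2(N_k)$. We claim that
$$\|E_Uf-E^k_Uf\|_2\le2\|f-f'\|_2,\qquad\text{where }f'=E^k_{(U\cup U')^{-\delta_k}}f.\tag{4}$$
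Balls are connected, so $(U\cup U')^{-\delta}=U^{-\delta}\cup U'^{-\delta}$. Applying (I) in $A$ and in $N_k$ shows that $E_Uf'$ and $E^k_Uf'$ both equal $E^k_{U^{-\delta_k}}f'$. This gives (4).

By (3) and (4), $E^k_U\to E_U$ for every bounded open $U$ with thin boundary.

By (a) at level $k+1$, together with (4),
$$\|E_Vf-E_V^{k+1}f\|_2\le2/(k+1)\qquad(f\in F_k,\ V\in\{V_k,V_k'\}).$$
Now (1) follows from (T3) for $k\in J$, and from (b) for $k\notin J$.

**Step 4: (N4).** For $g\in G$, let $T^k_g=\alpha^k_gE^k_{\mathbb R^d}$, where $\alpha^k$ is the action on $N_k$. If $f\in F_m$, $g\in G_m$ and $k\ge m$, then (T2) gives
$$\|T^{k+1}_gf-T^k_gf\|_2\le2^{-k}.$$
So the contractions $T^k_g$ converge to an isometry $T_g$. On each vector the convergence is uniform over $G_m$, so $g\mapsto T_g$ is continuous on $G_m$. The identity $T^k_gT^k_h=T^k_{gh}$ passes to the limit. Thus $T$ is a unitary representation of $G$ that fixes $1$.

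For $a\in N_m$, the sequence $\alpha^k_g(a)$ is bounded and converges in $L^2$. It therefore converges strongly to some $\alpha_g(a)\in A$, and $T_ga=\alpha_g(a)T_g$. Hence $\alpha_g=\operatorname{Ad}T_g$ is a state-preserving action of $G$ on $A$.

If $U$ is a ball, then $U$ and $gU$ have thin boundaries. So the identity $T^k_gE^k_U=E^k_{gU}T^k_g$ passes to the limit. So does $T^k_gE^k_U=E^k_U$ when $g|_U=\mathrm{id}$. By (N1), covariance and locality follow for all open sets.

It remains to pass to arbitrary smooth diffeomorphisms. Such a $g$ agrees on any given ball $B$ with some $g_B\in G$. To see this, compose with an affine map so that $g(0)=0$ and $Dg(0)=1$. Then cut off, outside a large ball, the vector field generating the isotopy $g(tx)/t$, $0\le t\le1$.

Put $\alpha_g=\alpha_{g_B}$ on $A(B)$. By locality this is a well-defined state-preserving action on $\bigcup_BA(B)$. It therefore extends to $A$, and it is covariant and local.

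For continuity, let $g_i\to\mathrm{id}$ smoothly, and let $\chi$ be a compactly supported smooth function equal to $1$ on $B$. The maps $\mathrm{id}+\chi\cdot(g_i-\mathrm{id})$ eventually lie in $G_2$ and tend to the identity there. So $\alpha_{g_i}a\to a$ in $L^2$ for $a\in A(B)$.

**Step 5: blackness.** Let $f$ be linear. Then $\psi(f)=0$ and $f=\sum_IE_If$, where $I$ runs over the component slabs of $V_k$ and $V'_k$. By (N1),
$$f=E_{V_k}f+E_{V'_k}f.\tag{5}$$
The right side tends to $0$ along $J$, so $f=0$.

**Step 6: nonisomorphism.** Suppose $\theta:A^J(O)\to A^{J'}(O)$ is a local isomorphism, and let $a\in A^J(O)$. Let $k\to\infty$ in $J'\setminus J$. The bounded sequence $a_k=E_{V_k}a\in A^J(O\cap V_k)$ tends to $a$ $\sigma$-strongly. Hence $\theta(a_k)\to\theta(a)$ in $L^2$.

In $A^{J'}$, however, $\theta(a_k)=E_{V_k}\theta(a_k)\to\psi(\theta(a))1$ by (1). So every element of $A^J(O)$ is scalar, contradicting (N1). ∎

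## 3. Frames and witness regions

Let $Y=\mathbb R^d\times GL_d(\mathbb R)$, and write $\widetilde U=U\times GL_d(\mathbb R)$. The group $G$ acts on $Y$ by
$$g(x,e)=(gx,Dg(x)e).$$
This action preserves the measure $\mu=|\det e|^{-d-1}dx\,de$, where $de$ is Lebesgue measure on matrices.

For $\varepsilon>0$, the *witness region* of $y=(x,e)$ is
$$R(y)=\{(x+\varepsilon eu,\ ev):|u|<1,\ \|v-1\|<\tfrac12\}.$$
Its projection to $\mathbb R^d$ lies within $\varepsilon\|e\|$ of $x$. In the coordinates $(u,v)$ we have $\mu=\varepsilon^d|\det v|^{-d-1}du\,dv$. So $\nu_\varepsilon=\mu(R(y))$ is a constant multiple of $\varepsilon^d$, independent of $y$.

**Lemma 2.** *Let $W\subset Y$ be compact and $n\ge2$.*

1. *The quantity $\displaystyle\eta(\varepsilon)=\sup_{y\in W,\,g\in G_n}\mu\big(gR(y)\,\triangle\,R(gy)\big)/\nu_\varepsilon$ tends to $0$ with $\varepsilon$.*
2. *For fixed $\varepsilon$ and all large $p$, both combs $V\in\{V_{n,p},V'_{n,p}\}$ satisfy $\mu(R(y)\setminus\widetilde V)\ge\nu_\varepsilon/(2n)$ for all $y\in W$.*

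**Proof.** (1) In the coordinates around $y$ and $gy$, the map $g$ reads
$$u'=(\varepsilon Dg(x)e)^{-1}\big(g(x+\varepsilon eu)-g(x)\big),\qquad v'=(Dg(x)e)^{-1}Dg(x+\varepsilon eu)\,ev.$$
The bounds defining $G_n$ give $|u'-u|+\|v'-v\|\le C\varepsilon$ on $R(y)$, with $C=C(W,n)$. Thus $\mu(gR(y)\setminus R(gy))=O(\varepsilon^{d+1})$. The two sets have equal measure, so the symmetric difference is twice this.

(2) Take a point of $R(y)$ with law $\mu/\nu_\varepsilon$. Its first coordinate is a translate and dilate of the first coordinate of a uniform point of the unit ball. The dilation factor is bounded below on $W$, so the densities of these variables have uniformly bounded variation. The probabilities of the two combs are therefore $1-1/n+O(1/p)$ and $1/n+O(1/p)$, uniformly on $W$. ∎

## 4. The Poisson twist

Let $Q$ be a finite-dimensional $C^*$-algebra with a faithful positive functional $\varphi$, and put $\kappa=\varphi(1)$. We use the following elementary case of noncommutative Poisson algebras (compare [CJ]).

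For $W\subset Y$ of finite measure, let
$$N[W]=\bigoplus_{m\ge0}L^\infty(W^m;Q^{\otimes m})^{S_m}.$$
Here $S_m$ permutes the points and the tensor legs simultaneously. An element is thus a bounded measurable function assigning to each finite $\omega\subset W$ an operator $a(\omega)\in Q^{\otimes\omega}$. With $\Pi$ a Poisson process of intensity $\kappa\mu$, define
$$\psi(a)=\mathbb E\big[(\varphi/\kappa)^{\otimes(\Pi\cap W)}\big(a(\Pi\cap W)\big)\big].$$
The modular group acts pointwise, by tensor powers of the modular group of $\varphi$.

We have $N[W\sqcup W']=N[W]\,\overline\otimes\,N[W']$, with the product state. Let $N$ be the inductive limit, and let $N(U)$ be generated by the $N[W]$ with $W\subset\widetilde U$. The group $G$ acts by moving the points. Call an element *local* if it lies in some $N[W]$ with $W$ compact.

This is a stage. Indeed, for $a\in N[W]$ and $S\subset W$, the element $a'(\omega)=a(\omega\setminus S)\otimes1$ of $N[W\setminus S]$ agrees with $a$ unless $\Pi$ meets $S$. Hence
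$$\|a-a'\|_2\le2\|a\|\,(\kappa\mu(S))^{1/2}.$$
This gives (S1), density of the local elements, and continuity along increasing unions. Then (N1) and (N2) follow from the tensor decomposition. Continuity in (S2) follows by bounded convergence for the dense set of $a\in N[W]$ with continuous components and with $W$ compact, $\mu(\partial W)=0$.

**Proposition 3.** *The Poisson stages form a twistable class. One may take*
$$Q'=(D\otimes Q)\oplus\mathbb C,\qquad\varphi'=(\operatorname{Tr}\otimes\varphi)\oplus\beta$$
*for some $\beta>0$, with either $D=\mathbb C^n$ or $D=M_n$. If $D=M_n$, then for $z$ in the centre of $N'$ and $f\in L^2(N)$ with $\psi(f)=0$,*
$$|\langle z,jf\rangle|\le n^{-1/2}\|z\|_2\|f\|_2.\tag{6}$$

**Proof.** By density, we may assume that $F$ consists of elements $a\in N[W]$ with $W$ compact and $\|a\|_2\le1$. This reduction is legitimate because we will make the left side of (T2) arbitrarily small, and the bound in (T3) arbitrarily close to $n^{-1/2}$.

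Let $K$ be the closure of $G_nW$. It is compact and contains $W$. Put $\beta=L/\nu_\varepsilon$. We choose first $L$ large, then $\varepsilon$ small, then $p$ large.

*The embedding.* Let $M\subset N'$ be the Poisson algebra of $(\mathbb C^n\otimes Q)\oplus\mathbb C$, where $\mathbb C^n$ is the diagonal of $D$. It is a subalgebra invariant under all $\alpha_g$ and $E_U$. Its local elements are operator-valued functions of the following data:

- a Poisson process $\Pi$ of intensity $n\kappa\mu$, each point of which carries a copy of $Q$;
- independent uniform colours $c(y)\in\mathbb Z/n$ for $y\in\Pi$;
- an independent Poisson process $\Xi$ of intensity $\beta\mu$, the witnesses.

For $i\in\mathbb Z/n$ put
$$\Pi_i=\{y\in\Pi:\ c(y)+1_K(y)\,\#(\Xi\cap R(y))\equiv i\pmod n\}.$$
Given $\Pi$ and $\Xi$, the modified colours are still independent and uniform. So the $\Pi_i$ are independent Poisson processes of intensity $\kappa\mu$.

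For any local $a\in N[W_0]$, let $j_i(a)=a(\Pi_i\cap W_0)\otimes1$. Each $j_i$ is a state-preserving $*$-homomorphism that intertwines the modular groups, so it extends to an embedding of $N$. Set $j=j_0$.

The vectors $j_i(a)-\psi(a)1$ are pairwise orthogonal. Therefore
$$\Big\|\frac1n\sum_ij_i(a)-\psi(a)1\Big\|_2\le n^{-1/2}\|a\|_2.\tag{7}$$

*(T1).* This holds as soon as $\varepsilon\max_{(x,e)\in K}\|e\|<r$.

*(T2).* Let $a\in F$ and $g\in G_n$. Since $gW\subset K$, the element $\alpha_g^{-1}j\alpha_g(a)$ is given by the same formula as $j(a)$, with $R(y)$ replaced by $g^{-1}R(gy)$. The two agree unless some $y\in\Pi\cap W$ has a witness in $R(y)\triangle g^{-1}R(gy)$. Bounding this probability by the expected number of such pairs gives
$$\|\alpha_gja-j\alpha_ga\|_2^2\le4\|a\|^2\,n\kappa\mu(W)\,L\,\eta(\varepsilon).$$
For fixed $L$ this tends to $0$ with $\varepsilon$.

*(T3).* Let $\bar a$ be obtained from $j(a)$ by integrating out $c$ and $\Xi$. Every $j_i(a)$ gives the same result, so (7) implies
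$$\|\bar a-\psi(a)1\|_2\le n^{-1/2}.$$
Let $V$ be one of the two combs. Let $\mathcal E$ be the conditional expectation on $M$ that integrates out only the witnesses outside $\widetilde V$. On $M$ we have $E_V=E_V\mathcal E$. So it suffices to make $\|\mathcal Eja-\bar a\|_2$ small.

Let $\tau(L)$ be the supremum, over Poisson variables $X$ of mean at least $L/(2n)$, of the total variation distance between $X\bmod n$ and the uniform law. For an $n$-th root of unity $\zeta\ne1$ we have $|\mathbb E\zeta^X|=\exp((\operatorname{Re}\zeta-1)\mathbb EX)$. Hence $\tau(L)\to0$ as $L\to\infty$.

Let $\Omega_\varepsilon$ be the event that the regions $R(y)$, $y\in\Pi\cap W$, are pairwise disjoint. These finitely many points almost surely have distinct positions in $\mathbb R^d$, so $\mathbb P(\Omega_\varepsilon)\to1$ as $\varepsilon\to0$.

Condition on $\Pi$, $c$ and $\Xi\cap\widetilde V$. On $\Omega_\varepsilon$, the counts $\#(\Xi\cap R(y)\setminus\widetilde V)$, for $y\in\Pi\cap W$, are independent Poisson variables. For large $p$ their means are at least $L/(2n)$, by Lemma 2. The modified colouring of $\Pi\cap W$ is then within total variation distance $\tau(L)\,\#(\Pi\cap W)$ of uniform. Consequently
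$$\|\mathcal Eja-\bar a\|_2\le2\|a\|\Big(\tau(L)\,\|\#(\Pi\cap W)\|_2+\mathbb P(\Omega_\varepsilon^c)^{1/2}\Big).$$
This is small for large $L$ and small $\varepsilon$.

*Inequality (6).* Let $s\in M_n$ be the cyclic shift and $w=(s\otimes1)\oplus1\in Q'$. Then $\operatorname{Ad}w$ preserves $\varphi'$ and induces a state-preserving automorphism $\theta$ of $N'$.

For compact $W_0$, the restriction of $\theta$ to $N'[W_0]$ is inner, implemented by $\omega\mapsto w^{\otimes\omega}$. The expectation of $z$ onto $N'[W_0]$ is central there, so $\theta$ fixes it. Letting $W_0\uparrow Y$ gives $\theta(z)=z$.

Composition with $\theta$ permutes the $j_i$ cyclically. So $\langle z,ja\rangle=\langle z,\frac1n\sum_ij_ia\rangle$ for local $a$, and (7) gives (6). ∎

## 5. The free twist

We use Voiculescu's free Gaussian functor [VDN]. For a real Hilbert space $H$, the tracial algebra $\Gamma(H)$ is generated by semicircular elements $s(h)$ with $\|s(h)\|_2=\|h\|$. Its $L^2$-space is the full Fock space of $H_{\mathbb C}$. Orthogonal subspaces generate free subalgebras. If $H$ is separable and infinite-dimensional, then $\Gamma(H)\cong L(\mathbb F_\infty)$.

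A *free stage* is $N=\Gamma(L^2(Y,\mu;\mathbb R^q))$ for some $q\ge1$. Let $N[W]$ be generated by the $s(h)$ with $h$ supported in $W$, and let $N(U)=N[\widetilde U]$. The operators $E_U$ and $\alpha_g$ act on Fock space letter by letter, and the stage axioms follow at once.

**Proposition 4.** *The free stages form a twistable class. One may take $N'=N*B=j(N)*B$, where $B=\Gamma(L^2(Y,\mu;\mathbb R))$.*

**Proof.** The algebra $N*B$ is the free stage of multiplicity $q+1$. We will make the left sides of both (T2) and (T3) arbitrarily small. By density and linearity, it then suffices to treat finitely many unit vectors $f$, each of some degree $l\ge1$ and supported in $W^l$, with $W$ compact. Let $K$ be the closure of $G_nW$.

*The embedding.* Put
$$\xi_y=\nu_\varepsilon^{-1/2}1_{R(y)},\qquad v(y)=\exp(iL\,s(\xi_y))\in B.$$
Recall that $\|e^{ia}-e^{ib}\|_2\le\|a-b\|_2$ for self-adjoint elements of a tracial algebra. In particular, $v$ is continuous into $L^2(B)$.

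Partition $K$ into finitely many Borel sets $K_i$ of small diameter, and pick $y_i\in K_i$. Put $u(y)=v(y_i)$ on $K_i$, and $u(y)=1$ on $K_0=Y\setminus K$. Once $L$ and $\varepsilon$ are fixed, $\gamma=\sup_{y\in K}\|u(y)-v(y)\|_2$ can be made arbitrarily small.

Suppose $C$ is free from $B$ and $w\in B$ is unitary. Then $wCw^*$ and $B=wBw^*$ are free and generate $C*B$. So $C*B$ has a trace-preserving automorphism equal to $\operatorname{Ad}w$ on $C$ and to the identity on $B$.

Apply this to each $C=N[K_i]$, $i\ge1$, with $w=v(y_i)$. Extend by the identity on the other free factors, and compose. We obtain an automorphism of $N*B$ that fixes $B$. Let $j$ be its restriction to $N$. Then $N'=j(N)*B$. Property (T1) holds when $\varepsilon$ and the diameters are small.

*A formula for $j$.* Cut each word of the Fock space of $N'$ at its letters from $N$. This identifies
$$L^2(N')=\bigoplus_{l\ge0}L^2\big(Y^l;(\mathbb C^q)^{\otimes l}\big)\otimes L^2(B)^{\otimes(l+1)}.$$
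In these terms,
$$(jf)(y_1,\dots,y_l)=f(y_1,\dots,y_l)\otimes u(y_1)\otimes u(y_1)^*u(y_2)\otimes\cdots\otimes u(y_l)^*.\tag{8}$$
To check (8), it suffices to apply $j$ to an alternating product of centred elements of the $N[K_i]$. Split each resulting factor from $B$ into its scalar and centred parts. Every word obtained is reduced, so its Fock vector is the concatenation of its factors. Between two letters from the same $K_i$, the leg $u(y)^*u(y')$ equals $1$, as it should.

*(T3).* Expand $v(y)=\sum_mc_m(L)\,\xi_y^{\otimes m}$. The $c_m(L)$ are the coefficients of $t\mapsto e^{iLt}$ in the orthonormal polynomials of the semicircle law. Thus $\sum_m|c_m(L)|^2=1$, and each $c_m(L)\to0$ as $L\to\infty$ by the Riemann–Lebesgue lemma.

The operator $E_V$ acts on every leg of (8) as a projection. Using only the first $B$-leg and Lemma 2, we get for large $p$
$$\|E_Vjf\|_2\le\gamma+\Big(\sum_m|c_m(L)|^2\big(1-\tfrac1{2n}\big)^m\Big)^{1/2}.$$
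The sum tends to $0$ as $L\to\infty$.

*(T2).* The vector $\alpha_g^{-1}j\alpha_gf$ is given by (8) with $u(y)$ replaced by $\alpha_g^{-1}u(gy)$. For $y\in W$ and $g\in G_n$, these two unitaries differ in $L^2$ by at most $2\gamma+L\,\eta(\varepsilon)^{1/2}$. Telescoping gives
$$\|\alpha_gjf-j\alpha_gf\|_2\le2l\big(2\gamma+L\,\eta(\varepsilon)^{1/2}\big).$$

Choose $L$ large, then $\varepsilon$ small, then the partition fine, then $p$ large. ∎

## 6. Proofs of Theorem A and Corollary C

Apply Proposition 1 to a continuum of infinite sets $J$ with pairwise finite intersections. The resulting covariant black noises are pairwise not locally isomorphic. It remains to identify their algebras.

**Kind 1.** Use Poisson stages with $Q_1=\mathbb C$ and $D=\mathbb C^n$ at every twist. All stages are commutative.

**Kind 3.** Use free stages. By Proposition 4, $A\cong N_1*B*B*\cdots\cong L(\mathbb F_\infty)$.

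**Kind 2.** Use Poisson stages with $D=M_n$ at every twist, starting as follows.

| Type | $Q_1$ | Density of $\varphi_1$ | Group $\Lambda$ |
|---|---|---|---|
| $\mathrm{II}_1$ | $\mathbb C$ | $1$ | $\{1\}$ |
| $\mathrm{III}_\lambda$, $0<\lambda<1$ | $M_2$ | $\operatorname{diag}(1,\lambda)$ | $\lambda^{\mathbb Z}$ |
| $\mathrm{III}_1$ | $M_3$ | $\operatorname{diag}(1,2,3)$ | $2^{\mathbb Z}3^{\mathbb Z}$ |

The modular operator of $A$ is then diagonalizable with eigenvalues in $\Lambda$.

*Injectivity.* Each $N_k[W]$ with $W$ compact is of type I. Injectivity passes to increasing limits and to ranges of conditional expectations. So every $A(U)$ is injective.

*Factoriality.* Let $z$ be central in $A$ with $\psi(z)=0$. Its expectation $z_k$ onto $N_k$ is central in $N_k$. For $k\in J$, inequality (6) gives
$$\|z_k\|_2^2=\langle z_{k+1},z_k\rangle\le n_k^{-1/2}\|z\|_2^2.$$
Since $z_k\to z$, we get $z=0$. So $A$ is a factor.

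If $O$ is a finite union of balls, then $A=A(O)\,\overline\otimes\,A(\mathbb R^d\setminus\overline O)$ by (N1)–(N3). So $A(O)$ is a factor. A central element of a general $A(U)$ has scalar expectation onto $A(O)$ for every such $O\subset U$, and is therefore scalar.

*Type.* In the first row $\psi$ is a trace. For $U\neq\emptyset$, the factor $A(U)$ contains infinitely many independent nontrivial subalgebras, so it is of type $\mathrm{II}_1$.

For the other rows we use Connes' formula [Co]. For a factor $M$ with modular group $\sigma$, the closed group $S(M)\cap(0,\infty)$ is the intersection of the spectra of $\sigma|_{eMe}$, over the nonzero projections $e$ of the centralizer.

Let $\gamma$ be one of the listed generators of $\Lambda$. There is a nonzero local $v\in N_1$ with $\sigma_t(v)=\gamma^{it}v$: take a suitable matrix unit on the one-point configurations in some $W$, and $0$ on all others. It lies in the algebra of some ball. Use affine maps to move it to elements $v_i\in A(B_i)$, where the $B_i\subset U$ are concentric balls shrinking to a point.

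Let $e\ne0$ be a projection in the centralizer of $A(U)$, and put $e_i=E_{U\setminus\overline B_i}\,e$. These are contractions in the centralizer, and $e_i\to e$ in $L^2$ by (N1) and (N3). The $v_i$ are eigenoperators with the same norm and eigenvalue, so right multiplication by $v_i$ is bounded on $L^2$ uniformly in $i$. Hence $\|ev_ie-e_iv_ie_i\|_2\to0$. By tensor independence,
$$\|e_iv_ie_i\|_2=\|e_i^2\|_2\|v\|_2\to\|e\|_2\|v\|_2>0.$$
So $ev_ie\ne0$ for large $i$, and $\gamma\in S(A(U))$. Therefore $S(A(U))\cap(0,\infty)$ is the closure of $\Lambda$ in $(0,\infty)$. This proves Theorem A. ∎

**Proof of Corollary C.** Take a noise of kind 2 over $\mathbb R$. Let $M=A((0,\infty))$ and let $\rho_t$ be translation by $t$. By the uniqueness theorems of Connes and Haagerup, $M$ is the injective factor of the chosen type. The semigroup is pure, because $E_{(t,\infty)}\to E_\emptyset$ as $t\to\infty$.

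We have $M=A((0,t))\,\overline\otimes\,\rho_t(M)$. Put $H_t=L^2(A((0,t)))$. The map $a\otimes b\mapsto a\rho_t(b)$ is a unitary $H_t\otimes L^2(M)\to L^2(M)$. Under it, $T\mapsto1\otimes T$ is the required extension, and its product system is $(H_t)$.

Let $(u_t)$ be a unit of this system. Inner products of units are exponential functions of $t$ [Ar]. So after rescaling, $\langle1,u_t\rangle=1$ and $\|u_t\|^2=e^{at}$. Then
$$\|E_{V_k}u_1\|^2=e^{a(1-1/n_k)}.$$
By (1) the left side tends to $1$ along $J$. Thus $a=0$ and $u_t=1$. The system is nontrivial and has only one unit up to rescaling, so it is of type $\mathrm{II}_0$.

Finally, suppose two of our semigroups are cocycle conjugate. After an isomorphism, $\rho'_t=\operatorname{Ad}w_t\circ\rho_t$ for a unitary cocycle $w$. Since $w_1=w_s\rho_s(w_{1-s})$, the map $\operatorname{Ad}w_1$ carries $\rho_s(M)$ onto $\rho'_s(M)$ for $0\le s\le1$. By factoriality, $A((s,t))=\rho_t(M)'\cap\rho_s(M)$. So the two noises are locally isomorphic over $(0,1)$, and they are the same member of the family. ∎

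## 7. Proof of Theorem B

The slab algebras of a covariant noise form a locally minimal continuous Bernoulli shift. So Theorem A covers every type except $\mathrm I_n$ with $n\ge2$, and $\mathrm{III}_0$. For these two we use symmetries of the extra dimensions.

### Type $\mathrm I_n$

Let $P=PU(n)$ act by conjugation on the Hermitian matrices $\mathbb R^{n^2}$. Take a commutative covariant black noise $Z$ over $\mathbb R\times\mathbb R^{n^2}$, with slab algebras $Z_I$. The group $P$ preserves each $Z_I$ and commutes with time translation. Put
$$A_I=(Z_I\otimes M_n)^P,\qquad A=A_{\mathbb R},$$
with the product trace.

The expectation onto $A_I$ is the restriction of $E_I\otimes\mathrm{id}$. For disjoint intervals, the product of two such expectations maps $A$ into $M_n^P=\mathbb C$. So this is a continuous Bernoulli shift. It is black, since the matrix entries of a linear vector are linear for $Z$.

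Let $I$ be a nondegenerate interval. We claim that $P$ acts essentially freely on a point realization [Ma] of $Z_I$.

Take a bounded open subinterval $I_1$. Some element of $P$ moves a small ball in its slab to a disjoint ball, so $P$ acts nontrivially on $L^2(Z_{I_1})$. There is therefore a nontrivial finite-dimensional subrepresentation. It is faithful, because $P$ is simple. A basis of it defines an equivariant random vector in some $\mathbb C^q$, and by linear independence no proper subspace contains this vector almost surely.

Affine maps of the time coordinate commute with $P$. They give infinitely many independent equivariant copies of the random vector, in disjoint subintervals of $I$. These copies almost surely span $\mathbb C^q$. Hence almost every stabilizer is trivial, which proves the claim.

Since $P$ is compact, the space of $Z_I$ is therefore a product $X_I\times P$, with $P$ acting by translation on the second factor. Restricting equivariant functions to $X_I\times\{1\}$ gives $A_I\cong L^\infty(X_I)\otimes M_n$. This algebra is of type $\mathrm I_n$.

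For local minimality it suffices to treat adjacent nondegenerate intervals $I,I'$. Setting the $P$-coordinate of $I$ equal to $1$ identifies
$$A_{I\cup I'}=L^\infty(X_I\times X_{I'}\times P)\otimes M_n.$$
Here $A_I=L^\infty(X_I)\otimes M_n$. The algebra $A_{I'}$ contains $L^\infty(X_{I'})$ and the functions $k\mapsto kak^{-1}$ for $a\in M_n$. The matrix entries of these functions lie in $A_I\vee A_{I'}$ and separate the points of $P$. So $A_I\vee A_{I'}=A_{I\cup I'}$.

### Type $\mathrm{III}_0$

Let $Z$ be a commutative covariant black noise over $\mathbb R^2$ from Section 6, with slab algebras $Z_I$. Let $\beta$ be unit translation in the second coordinate. It preserves each $Z_I$ and commutes with time translation. It is mixing, by (N1).

Let $C$ be a type $\mathrm{III}_{1/2}$ black noise over $\mathbb R$ from Section 6. Its modular group is a circle action with spectral subspaces
$$C^{(m)}=\{x:\sigma_t(x)=2^{imt}x\},$$
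and $C^{(1)}\ne0$. In a $\mathrm{III}_\lambda$ factor, a faithful normal state with $\sigma_{2\pi/|\log\lambda|}=\mathrm{id}$ has factorial centralizer [Co, Théorème 4.2.6]. So $C^{(0)}$ is a factor.

Work in $(Z\rtimes_\beta\mathbb Z)\,\overline\otimes\,C$ with the product state, and let $u$ implement $\beta$. The circle action gives a normal $*$-homomorphism $\pi$ on $C$ with $\pi(x)=u^m\otimes x$ for $x\in C^{(m)}$. Put
$$A_I=(Z_I\otimes1)\vee\pi(C_I),\qquad A=A_{\mathbb R}.$$
These algebras are modular invariant. They are locally minimal because the $Z_I$ and the $C_I$ are.

The elements $zu^m\otimes x$, with $z\in Z_I$ and $x\in C_I\cap C^{(m)}$, span a dense $*$-subalgebra of $A_I$. The map $zu^m\otimes x\mapsto z\otimes x$ extends to a unitary
$$L^2(A)\to L^2(Z)\otimes L^2(C).$$
It carries the time shift to the product shift, and $E_I$ to $E_I\otimes E_I$. So $(A_I)$ is a continuous Bernoulli shift.

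*Blackness.* Let $f$ be linear, and let $V_k,V_k'$ be the combs of $Z$, viewed also as subsets of the time axis. As in (5),
$$f=(E_{V_k}\otimes E_{V_k})f+(E_{V_k'}\otimes E_{V_k'})f.$$
Apply $(1-E_\emptyset)\otimes1$ and use (1) for $Z$. This shows that $f\in1\otimes L^2(C)$. Since $C$ is black, $f=0$.

*Factoriality.* The centralizer of $A$ is $Z\,\overline\otimes\,C^{(0)}$, whose centre is $Z\otimes1$. So a central element of $A$ lies in $Z\otimes1$. It commutes with $u\otimes x$ for a nonzero $x\in C^{(1)}$, so it is $\beta$-invariant and hence scalar.

*Type.* The state is not a trace, so $A$ is of type III by [HKK, Theorem 3.2.1]. Let $m\ne0$. Since $\beta^m\ne\mathrm{id}$ and $Z$ is commutative, there is a nonzero projection $e\in Z$ with $e\beta^m(e)=0$. Then
$$e(zu^m\otimes x)e=0\qquad(z\in Z,\ x\in C^{(m)}).$$
So $2^m$ is not in the spectrum of the modular group on $eAe$. Connes' formula gives $S(A)=\{0,1\}$, and $A$ is of type $\mathrm{III}_0$. ∎
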